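\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\wmin}{w_{\min}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Parallel Pancakes with Centered Components:\\ The Complexity of Learning Zero-Mean Gaussian Mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

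\begin{document}
\maketitle

\begin{abstract}
Mixtures of \emph{centered} (zero-mean) Gaussians escape the known lower bounds for Gaussian mixtures, because they cannot match even four moments of a single Gaussian. Anderson, Bafna, Buhai, Kothari and Steurer used this to cluster well-separated centered mixtures in time $\poly(d)\cdot f(1/\wmin)$, where $\wmin$ is the smallest weight and $f$ is a tower of four exponentials.

We show that learning centered mixtures is nevertheless as hard as Learning With Errors (LWE). This holds for mixtures of $k=\poly(d)$ centered Gaussians with \emph{equal weights} and polynomial condition number, learned to total variation error $1/k$. Unconditionally, statistical query algorithms for this task have complexity $2^{\Omega(d)}=2^{k^{\Omega(1)}}$. The proof rests on an exact identity that hides a thin component inside a fixed, non-Gaussian centered mixture.

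We also show that a single exponential suffices. With no separation assumption, every centered mixture with condition number $\kappa$ can be learned to error $\eps$ in time $\poly(d,\log\kappa)\cdot 2^{\poly(1/\wmin,1/\eps)}$, from polynomially many samples and with an inverse-polynomial fraction of outliers. Under subexponential LWE, the task above therefore has complexity $\poly(d)\cdot 2^{k^{\Theta(1)}}$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the time needed to learn a mixture $\sum_{i\le k}w_iN(0,\Sigma_i)$ of centered Gaussians on $\R^d$. The algorithm receives independent samples and must output a distribution that is $\eps$-close to the mixture in total variation. Polynomially many samples suffice for this~\cite{ABH18}, so the question is purely computational. Centered mixtures include the Gaussian models of subspace clustering and of mixed linear regression.

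For Gaussian mixtures with arbitrary means and covariances, the picture is by now familiar. They can be learned in polynomial time for each fixed $k$~\cite{BS10,MV10,BDJ22}. The exponent has to grow with $k$ for statistical query (SQ) algorithms~\cite{DKS17} and for sum-of-squares~\cite{DKPP24}, and a fully polynomial algorithm would break lattice-based cryptography~\cite{BRST21,GVV22}. These lower bounds use \emph{parallel pancakes}: thin components whose means are spread along a hidden direction so that the mixture imitates $N(0,I)$.

Much recent work studies classes that exclude this example. Mixtures with identity covariances can be clustered and learned in polynomial time~\cite{LL22,DK24,DD26}. With a common unknown covariance and minimum weight $\wmin$, the exponent of $d$ in clustering drops to a power of $\log(1/\wmin)$~\cite{BS23,ABBKS24}, and a logarithmic exponent is needed in the SQ model~\cite{DKKLP25}.

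\paragraph{Are centered mixtures easy?}
Anderson, Bafna, Buhai, Kothari and Steurer~\cite{ABBKS24} pointed out that parallel pancakes have exponentially small weights and nonzero means, and asked what happens without these features. For centered components they observed that the example disappears entirely: a one-dimensional centered mixture with the first four moments of $N(0,1)$ \emph{is} $N(0,1)$. They turned this into an algorithm that clusters well-separated centered mixtures in time $d^{O(1)}f(1/\wmin)$, where
\[f(x)=\exp(\exp(\exp(\exp(\tilde O(x^2))))).\]

Other results point the same way. Smoothed centered mixtures are learnable in polynomial time when $d\gtrsim k^2$~\cite{GHK15}, and mixtures of linear regressions in quasi-polynomial time~\cite{DK20}. To our knowledge, no superpolynomial lower bound was known for learning centered mixtures in total variation. A $\poly(d,k,1/\eps)$ algorithm was consistent with all existing evidence.

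\paragraph{Our results.}
We show that learning remains exponentially hard when both features are removed at once. Call a mixture \emph{uniform} if all its weights are $1/k$. Its \emph{condition number} is the ratio of the largest to the smallest eigenvalue over all its covariances.

\begin{theorem}[Main theorem 1, see Theorems~\ref{thm:sq} and~\ref{thm:lwe} for full versions]\label{thm:intro1}
There is a constant $C$ such that the following holds for $k\ge d^C$. Consider the task of learning, to error $1/k$, a uniform mixture of $k$ centered Gaussians on $\R^d$ with condition number at most $k$.
\begin{enumerate}
\item Every SQ algorithm makes $2^{\Omega(d)}$ queries or a query of tolerance $2^{-\Omega(d)}$.
\item Any algorithm with running time $T\le 2^{d/2}$ yields an algorithm for $d$-dimensional LWE with running time $T\cdot\poly(d)$.
\end{enumerate}
\end{theorem}

By Regev's reduction~\cite{Reg09}, a polynomial-time learner for centered mixtures would give polynomial-time quantum algorithms for approximating worst-case lattice problems within polynomial factors. If LWE needs time $2^{d^{\Omega(1)}}$, then learning needs time $2^{k^{\Omega(1)}}$, so quasi-polynomial time is ruled out as well. The bounds persist in any larger dimension, by appending independent Gaussian coordinates.

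Our second result matches this lower bound up to the power of $k$.

\begin{theorem}[Main theorem 2, see Theorem~\ref{thm:alg} for full version]\label{thm:intro2}
Every centered mixture with minimum weight $\wmin$ and condition number $\kappa$ can be properly learned to error $\eps$ in time
\[\poly(d,\log\kappa)\cdot 2^{\poly(1/\wmin,\,1/\eps)}.\]
The algorithm uses $\poly(d,\log\kappa,1/\wmin,1/\eps)$ samples and tolerates a $\poly(\wmin,\eps)$ fraction of outliers.
\end{theorem}

The earlier algorithms that need no separation have an exponent of $d$ that grows with $k$~\cite{BDJ22,CKS24}.

\paragraph{Clustering.}
Theorem~\ref{thm:intro2} also clusters any centered mixture whose components are at pairwise total variation distance $1-\poly(\wmin)$ (Corollary~\ref{cor:cluster}). Compared with~\cite[Theorem 1.1]{ABBKS24}, the running time has one exponential in place of four. The required separation and the tolerated fraction of outliers become polynomial, where they were doubly exponential. The price is a factor $\poly(\log\kappa)$, which is polynomial in the bit length of the parameters.

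\paragraph{Our key idea: change the null distribution.}
The four-moment obstruction says that a centered mixture cannot imitate \emph{a Gaussian}. A lower bound only needs it to imitate some fixed distribution. We construct one centered mixture that, for \emph{every} direction $v$, has an almost exact decomposition containing the Gaussians $N(0,I-\theta vv^\top)$, $0<\theta<1$, with inverse-polynomial weight. This mixture reveals nothing about $v$. A small change to the weights of those Gaussians then plants a pancake along $v$ that is visible only at high frequencies.

\paragraph{What remains open.}
Our hard mixtures have overlapping components, and the hardness is for error $1/k$. We do not determine the dependence on $k$ for constant error, or for clustering pairwise separated mixtures. We have not tried to optimize the polynomials.

\section{Technical Overview}

\subsection{Hiding a Pancake in a Centered Mixture}

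Let $\gamma$ be the standard Gaussian density, let $v$ be a unit vector, and write $y=\ip{v,x}$. For every $t$, the function $e^{-t^2y^2/2}\gamma(x)$ is a multiple of a centered Gaussian density. It is thin along $v$ when $t$ is large.

\paragraph{A continuum hides a pancake.}
Suppose a mixture contains a continuum of these Gaussians. We can add one very thin component and reweight the continuum slightly, so that the low frequencies of the change cancel. The difficulty is that the continuum itself gives $v$ away. We need further centered Gaussians, with positive weights, that cancel its dependence on $v$.

\paragraph{Slices of a mixture in one more dimension.}
Let $F(x,z)$ be any positive combination of centered Gaussians on $\R^d\times\R$. Each slice $x\mapsto F(x,ty)$ is a positive combination of centered Gaussians on $\R^d$. Integrate the slices against $|t|^{-3}$ and substitute $z=ty$. Taylor expansion at $z=0$ gives, as $\delta\to0$,
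\begin{equation}\label{eq:overview}
\int_{|t|\ge\delta}F(x,ty)\frac{dt}{|t|^3}
=\frac{F(x,0)}{\delta^2}+y^2h(x)+y^2\log\frac1{\delta|y|}\cdot\partial_z^2F(x,0)+o(1),
\end{equation}
where $h$ does not depend on $v$. The first term does not involve $v$. The second stops involving $v$ once we sum over an orthonormal basis containing $v$, because $\sum_l\ip{v_l,x}^2=\norm x^2$. Only the logarithmic term is left, and it vanishes if $\partial_z^2F(x,0)=0$.

\paragraph{Cancelling the logarithm.}
The continuum we want corresponds to $e^{-z^2/2}\gamma(x)$, which contributes $-\gamma(x)$ to $\partial_z^2F(x,0)$. To cancel it, we add Gaussians in which $z$ shifts one coordinate of $x$. Summed over the coordinates, their second derivatives form a Laplacian. By the heat equation, this is a derivative with respect to the scale of the Gaussian. Integrating over scales from $0$ to $1$ leaves exactly $+\gamma(x)$ (Lemma~\ref{lem:identity}).

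\paragraph{From the identity to a finite uniform mixture.}
The weight $|t|^{-3}$ has infinite mass. We replace it near $0$ by a positive weight of polynomial mass, with exponentially small error. We then add a little noise, which makes the components depend analytically on two parameters. Kane's theorem on designs~\cite{Kan15} turns the resulting continuous mixture into a uniform mixture of $\poly(d)$ components.

\paragraph{The reduction from LWE.}
The planted change has the form $g(y)\gamma(x)$, where $g$ is an average of high-frequency cosines. Gupte, Vafa and Vaikuntanathan~\cite{GVV22} turn an LWE sample into a Gaussian vector $x$ together with a noisy value of $\omega y$ modulo $2\pi$. The frequency $\omega$ can be chosen afresh for each sample, so rejection sampling produces the whole average $g$.

\subsection{Learning in Singly Exponential Time}

We add noise to the samples and remove it gradually, using the mixture learned at one noise level as a warm start for the next, in the spirit of~\cite{GKL24}. Given a warm start, rejection sampling leaves a centered mixture that contains a chosen component and has covariances $I+A_i$ with $\norm{A_i}_F$ independent of $d$.

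We then find a space of matrices, of dimension independent of $d$, that nearly contains the chosen $A_i$, and search it exhaustively. This step uses the Hessian identity of~\cite[Proposition 2.4]{ABBKS24}. There it is enforced by a sum-of-squares program whose rounding returns a space of exponential dimension. We observe that two spectral decompositions suffice, and that they return a space of polynomial dimension.

\section{Preliminaries}

We write $\gamma_\Sigma$ for the density of $N(0,\Sigma)$ and $\gamma=\gamma_I$, and we identify distributions with their densities. The norm $\norm\cdot$ is the Euclidean or spectral norm, and $\norm\cdot_1$ is the norm of $L^1(\R^d)$. We assume exact real arithmetic; polynomially many bits of precision suffice throughout.

\subsection{Models of Learning}

An algorithm \emph{learns} a class to error $\eps$ if, for every member, it outputs with probability $2/3$ a hypothesis within total variation distance $\eps$. As in~\cite{BRST21,GVV22}, a hypothesis is a program that evaluates a density, and the running time also bounds the time of one evaluation. This includes \emph{proper} learners, which output a mixture.

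An \emph{SQ algorithm} has no samples. It submits functions $f:\R^d\to[-1,1]$ and receives $\E f$ up to an adversarial additive error, called the tolerance. Our SQ bound allows hypotheses of any form.

\begin{definition}[LWE]
Let $q$ be a modulus, $\alpha>0$ a noise rate, and $s\in\Z^d$ a secret drawn from a given distribution. An LWE sample is $(\mathbf a,b)$, where $\mathbf a$ is uniform in $\Z_q^d$ and $b=\ip{\mathbf a,s}/q+N(0,\alpha^2)\bmod 1$. The problem is to distinguish independent LWE samples from samples in which $b$ is uniform in $\R/\Z$ and independent of $\mathbf a$.
\end{definition}

A standard choice, the one meant in Theorem~\ref{thm:intro1}, is a prime $q\in[d^2,2d^2]$, $\alpha=d^{-3/2}$, and a secret whose entries are rounded Gaussians of standard deviation $\alpha q$. Then $0<\norm s\le O(d)$ with high probability. With these parameters LWE is as hard as approximating GapSVP and SIVP within polynomial factors, under quantum reductions~\cite{Reg09,ACPS09}.

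\subsection{Designs and Polynomials}

The next fact was used in~\cite{DKKLP25} to build uniform parallel pancakes.

\begin{fact}[Designs, Theorem 4 in~\cite{Kan15}]\label{fact:kane}
Let $\nu$ be a Borel probability measure on a path-connected space $X$. Let $V$ be a space of bounded continuous functions of mean zero, of finite dimension $M>0$. Put $\Gamma=\sup_{f\in V\setminus\{0\}}\sup f/|\inf f|$. For every integer $k>(M-1)(\Gamma+1)$ there are points $x_1,\dots,x_k\in X$ with $\sum_if(x_i)=0$ for all $f\in V$.
\end{fact}

\begin{lemma}[Reproducing kernel]\label{lem:kernel}
Let $n\ge1$ and $a=1/(8n^2)$. For every $x\in[0,1]$ there is an explicit function $\Lambda_x$ supported on $[a,1]$, with $|\Lambda_x|\le4n^2$, such that $p(x)=\int p(u)\Lambda_x(u)\,du$ for all polynomials $p$ of degree less than $n$. In particular, $\sup_{[0,1]}|p|\le4n^2\int_0^1|p|$.
\end{lemma}
\begin{proof}
Let $L_i$ be the Legendre polynomial $P_i$ transported from $[-1,1]$ to $[a,1]$. For $u\in[a,1]$ put $\Lambda_x(u)=(1-a)^{-1}\sum_{i<n}(2i+1)L_i(x)L_i(u)$. Orthogonality gives the reproducing property. We have $|L_i|\le1$ on $[a,1]$. A point of $[0,a]$ corresponds to an argument of absolute value at most $1+4a\le\cosh(1/n)$. Since $|P_i(\cosh\theta)|\le\exp(i\theta)$ for $\theta\ge0$, we have $|L_i|\le e$ there. Hence $|\Lambda_x|\le en^2/(1-a)\le4n^2$.
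\end{proof}

\subsection{Robust Estimation and Hypothesis Selection}

\begin{fact}[Robust mean estimation~\cite{DKK17,SCV18}]\label{fact:mean}
Let $P$ be a distribution on $\R^N$ with covariance at most $\sigma^2I$, and let $\dtv(P',P)\le\eta$ for a small enough $\eta$. From $\poly(N,1/\eta)$ samples of $P'$, one can estimate the mean of $P$ to error $O(\sigma\sqrt\eta)$ in polynomial time, with probability $0.9$.
\end{fact}

\begin{fact}[Tournament~\cite{DL01,DK14}]\label{fact:tournament}
Suppose we are given $N$ distributions that can be sampled and evaluated efficiently, and one of them is $\eta$-close to $P$ in total variation. From $O(\eta^{-2}\log(N/\delta))$ samples of $P$, one can select a distribution that is $O(\eta)$-close to $P$, with probability $1-\delta$ and with $\poly(N,1/\eta,\log(1/\delta))$ operations.
\end{fact}

\section{Hiding a Pancake in a Centered Mixture}\label{sec:embed}

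Both lower bounds follow from the next theorem. It gives an efficient map $\Phi$, independent of $v$, that sends the standard Gaussian and a high-frequency perturbation of it to two uniform centered mixtures that are noticeably different.

\begin{theorem}[Embedding theorem]\label{thm:embed}
There is a constant $C$ such that the following holds for all large $d$ and all integers $K\ge d$. There are a distribution $\cB$ on $\R^d$, numbers $p,\zeta_0\in(0,1)$, and a function $c:[0,\infty)\to[-1/K,1/K]$ that vanishes on $[0,K)$, with the properties below. Let $\omega$ be distributed as $|N(0,1/\zeta_0)|$. For a unit vector $v$ and a distribution $A$, define
\[g(y)=\E_\omega\,c(\omega)\cos(\omega y),\qquad A_v(x)\propto\bigl(1+g(\ip{v,x})\bigr)\gamma(x),\qquad \Phi(A)=\bigl(pA+(1-p)\cB\bigr)*N(0,\zeta_0I).\]
For every $k\ge K^C$ there are uniform mixtures $\cM_0$ and $\cM_v$ (one for each $v$) of $k$ centered Gaussians, with condition number at most $K^C$, such that
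\begin{enumerate}
\item $\dtv(\cM_0,\Phi(\gamma))\le2^{-K}$ and $\dtv(\cM_v,\Phi(A_v))\le2^{-K}$;
\item $\dtv(\cM_0,\cM_v)\ge10K^{-C}$.
\end{enumerate}
Moreover, in time $\poly(K)$ one can evaluate $c$ and turn a sample of $A$ into a sample of $\Phi(A)$.
\end{theorem}

\textbf{Proof outline.} Section~\ref{sec:identity} proves the identity, and Section~\ref{sec:background} builds $\cB$ from it. Section~\ref{sec:plant} constructs $c$. Section~\ref{sec:design} passes to finite uniform mixtures. Throughout, we fix
\[n=4K^2,\qquad a=\frac1{8n^2},\qquad \zeta_0=n^{-3},\qquad \beta=\frac1{8n^2K}.\]

\subsection{The Identity}\label{sec:identity}

Let $e_1,\dots,e_d$ be the standard basis. For $x\in\R^d\setminus\{0\}$ and $z\in\R$, define
\[F(x,z)=(2\pi)^{-d/2}\left[\exp\Bigl(-\frac{\norm x^2+z^2}2\Bigr)+\sum_{j=1}^d\int_0^1r^{-d}\exp\Bigl(-\frac{\norm{x-ze_j}^2+z^2/d}{2r^2}\Bigr)dr\right].\]
Since $\norm{x-ze_j}^2+z^2/d\ge\norm x^2/(d+1)$, this is a smooth bounded function of $z$ for each $x\neq0$. Define the slices
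\[\Psi_{v,t}(x)=F(x,t\ip{v,x}),\qquad \bar\Psi_{v,t}=\tfrac12(\Psi_{v,t}+\Psi_{v,-t}),\qquad \Psi_0(x)=F(x,0).\]

\begin{lemma}[Basis independence]\label{lem:identity}
For all $x\ne0$ we have $\partial_z^2F(x,0)=0$. Consequently, the function
\[\sum_{l=1}^d\int_\R(\bar\Psi_{v_l,t}-\Psi_0)\frac{dt}{|t|^3}\]
is the same for every orthonormal basis $v_1,\dots,v_d$.
\end{lemma}
\begin{proof}
Omit the factor $(2\pi)^{-d/2}$. The first term of $F$ contributes $-e^{-\norm x^2/2}$ to the second derivative. The other terms contribute
\[\int_0^1\Bigl(\frac{\norm x^2}{r^4}-\frac{d+1}{r^2}\Bigr)r^{-d}e^{-\norm x^2/2r^2}dr=\int_0^1\frac{d}{dr}\Bigl[r^{-(d+1)}e^{-\norm x^2/2r^2}\Bigr]dr=e^{-\norm x^2/2}.\]
This proves the first claim. It follows that the integral
\[h(x)=\int_\R\Bigl(\frac{F(x,z)+F(x,-z)}2-F(x,0)\Bigr)\frac{dz}{|z|^3}\]
converges absolutely. By the substitution $z=t\ip{v_l,x}$, the $l$-th term of the sum equals $\ip{v_l,x}^2h(x)$. So the sum equals $\norm x^2h(x)$.
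\end{proof}

We next identify the Gaussians that make up the slices. Fix a unit vector $v$. For $\varphi\in[-\pi/2,\pi/2]$ and $j\in[d]$, put
\[\xi_0=\cos\varphi\cdot v,\quad t_0=\tan\varphi,\qquad\qquad \xi_j=\cos\varphi\cdot v+\sqrt d\sin\varphi\cdot e_j,\quad t_j=\frac{\sqrt d\sin\varphi}{\ip{v,\xi_j}}.\]
For $0\le j\le d$, let $\Sigma_j(\varphi)=I-vv^\top+\xi_j\xi_j^\top$.

\begin{lemma}[Components of the slices]\label{lem:components}
We have $\norm{\Psi_{v,t}}_1\le3d^{3/2}$ for all $t\in\R$. For every weight function $\mu\ge0$,
\[\int_\R\Psi_{v,t}\,\mu(t)\,dt=\int m_0(\varphi)\,\gamma_{\Sigma_0(\varphi)}\,d\varphi+\frac1d\sum_{j=1}^d\int\!\!\int_0^1m_j(\varphi)\,\gamma_{r^2\Sigma_j(\varphi)}\,dr\,d\varphi,\]
where $m_j(\varphi)=|t_j|^3\mu(t_j)\cdot\ip{v,\xi_j}^2/|\sin\varphi|^3$.
\end{lemma}
\begin{proof}
For each $j$, every real $t$ equals $t_j(\varphi)$ for exactly one $\varphi\in(-\pi/2,\pi/2]$. At $t=t_0$, the first term of $\Psi_{v,t}$ is $\cos\varphi\cdot\gamma_{\Sigma_0}$, and $dt_0=d\varphi/\cos^2\varphi$. This gives the first integral.

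Let $j\ge1$ and write $x=x'+\theta\xi_j$ with $x'\perp v$. Then $z=t_j\ip{v,x}=\theta\sqrt d\sin\varphi$ and $x-ze_j=x'+\theta\cos\varphi\cdot v$. Hence
\[\norm{x-ze_j}^2+z^2/d=\norm{x'}^2+\theta^2.\]
The map $(x',\theta)\mapsto x$ has Jacobian $|\ip{v,\xi_j}|$. So the integrand indexed by $(j,r)$ equals $|\ip{v,\xi_j}|\cdot\gamma_{r^2\Sigma_j}$. The formula now follows from $dt_j=\sqrt d\,d\varphi/\ip{v,\xi_j}^2$. The bound on the mass follows from $|\ip{v,\xi_j}|\le\sqrt{d+1}$.
\end{proof}

\subsection{The Background Mixture}\label{sec:background}

\begin{lemma}[A weight of polynomial mass]\label{lem:weight}
There is an explicit even function $\mu\ge0$ such that
\begin{enumerate}
\item $\mu(t)=|t|^{-3}$ for $|t|>1/8$, and $|t|^3\mu(t)\ge\min(t^4,1/2)$ for all $t$;
\item $\int\mu=O(n^2)$;
\item $\bigl\lVert\int(\bar\Psi_{v,t}-\Psi_0)(\mu(t)-|t|^{-3})\,dt\bigr\rVert_1=O(d\,4^{-n})$ for every unit vector $v$.
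\end{enumerate}
\end{lemma}
\begin{proof}
With $\Lambda$ from Lemma~\ref{lem:kernel}, define for $u\in[0,1]$
\[W(u)=\min\{1,(u/a)^2\}+\int_0^a\bigl(1-(x/a)^2\bigr)\Lambda_x(u)\,dx.\]
Then $\int_0^1u^i(W(u)-1)\,du=0$ for $0\le i<n$. The second term of $W$ vanishes on $[0,a)$ and has absolute value at most $4n^2a=1/2$. So $W=(u/a)^2$ on $[0,a)$ and $1/2\le W\le3/2$ on $[a,1]$. For $|t|\le1/8$, put $\mu(t)=W(64t^2)|t|^{-3}$. Property~1 is immediate. Under $u=64t^2$, the measure $|t|^{-3}dt$ on $[-1/8,1/8]$ becomes $64\,du/u^2$ on $[0,1]$. This gives $\int\mu=O(1/a)$, which is property~2.

For property~3, let $t$ be complex with $|t|\le1/4$. Put $y=\ip{v,x}$, and let $\Pi$ be the projection onto the span of $v$ and $e_j$. Then
\[\mathrm{Re}\bigl(\norm x^2-2tyx_j+(1+1/d)t^2y^2\bigr)\ge\norm x^2-\tfrac58\norm{\Pi x}^2.\]
So the $(j,r)$ integrand of $\Psi_{v,t}$ is dominated by a function of integral at most $8/3$ that does not depend on $t$. The same holds for the first term. Thus $t\mapsto\Psi_{v,t}$ is an analytic $L^1$-valued function on $|t|<1/4$, of norm at most $3(d+1)$. By Cauchy's estimates,
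\[\bar\Psi_{v,t}=\Psi_0+\sum_{i\ge1}t^{2i}f_i,\qquad\norm{f_i}_1\le3(d+1)16^i.\]
The function $f_1$ is the $L^1$ limit of $(\bar\Psi_{v,t}-\Psi_0)/t^2$ as $t\to0$. The pointwise limit is $0$ by Lemma~\ref{lem:identity}, so $f_1=0$. The integral in property~3 therefore equals
\[64\sum_{i\ge2}64^{-i}f_i\int_0^1u^{i-2}(W(u)-1)\,du.\]
The terms with $i<n+2$ vanish, and the rest have total norm $O(d\,4^{-n})$.
\end{proof}

For an orthonormal basis $V=(v_1,\dots,v_d)$, define
\[B_V=\sum_{l=1}^d\int_\R\Psi_{v_l,t}\,\mu(t)\,dt.\]
By Lemmas~\ref{lem:components} and~\ref{lem:weight}, this is a positive combination of centered Gaussians of total mass $K^{O(1)}$. Let $B$ denote $B_V$ for the standard basis. Since $\mu$ is even,
\[B_V=d\Bigl(\int\mu\Bigr)\Psi_0+\sum_l\int(\bar\Psi_{v_l,t}-\Psi_0)\,\mu(t)\,dt.\]
Lemmas~\ref{lem:identity} and~\ref{lem:weight} now give
\begin{equation}\label{eq:same}
\norm{B_V-B}_1=O(d^24^{-n})\qquad\text{for every orthonormal basis }V.
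\end{equation}
We set $\cB=B/\norm B_1$ and $p=1/(1+\norm B_1)\ge K^{-O(1)}$. Then $pA+(1-p)\cB=p(A+B)$ for every distribution $A$.

\subsection{Planting the Pancake}\label{sec:plant}

Define
\[\tilde c(\omega)=\beta\Bigl(1-\int_a^1e^{-(\zeta-\zeta_0)\omega^2/2}\Lambda_{\zeta_0}(\zeta)\,d\zeta\Bigr),\qquad c(\omega)=\tilde c(\omega)\cdot\mathbf 1[\omega\ge K].\]
Since $\zeta_0\le a$, we have $|\tilde c|\le\beta(1+4n^2)\le1/K$. Let $\tilde g(y)=\E_\omega\tilde c(\omega)\cos(\omega y)$. Evaluating the Gaussian integrals gives
\begin{equation}\label{eq:g}
\tilde g(y)=\beta e^{-y^2/2\zeta_0}-\beta\int_a^1\sqrt{\zeta_0/\zeta}\;e^{-y^2/2\zeta}\,\Lambda_{\zeta_0}(\zeta)\,d\zeta.
\end{equation}
The first term is the pancake. The second is a signed combination of thicker Gaussians that cancels its low frequencies.

\begin{lemma}[Properties of the perturbation]\label{lem:plant}
Let $y\sim N(0,1)$.
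\begin{enumerate}
\item $\sup|g-\tilde g|\le2^{-n}$ and $|\E g(y)|\le e^{-K^2/2}$.
\item $\E\,\tilde g(y)\cos(y/\sqrt{\zeta_0})\ge\beta\sqrt{\zeta_0}/3$.
\item If $v_1=v$, then $B_V+\tilde g(\ip{v,x})\gamma$ is a positive combination of the same Gaussians as $B_V$. Its mixing measure is at least half of that of $B_V$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $\omega<K$, and expand $e^{-(\zeta-\zeta_0)\omega^2/2}$ around $\zeta=\zeta_0$ to degree $n-1$. The Taylor polynomial integrates to $1$ against $\Lambda_{\zeta_0}$. On $[a,1]$ the remainder is at most $(K^2/2)^n/n!\le(e/8)^n$. So $|\tilde c(\omega)|\le2^{-n}$, which gives the first bound. The second follows from $\E\cos(\omega y)=e^{-\omega^2/2}$.

2. We have $\E\,e^{-y^2/2\zeta}\cos(y/\sqrt{\zeta_0})=\sqrt{\zeta/(1+\zeta)}\,\exp\bigl(-\zeta/(2\zeta_0(1+\zeta))\bigr)$. By~\eqref{eq:g} and $a/\zeta_0=n/8$, the expectation in the claim is at least $\beta\sqrt{\zeta_0}\,(1/2-4n^2e^{-n/32})$.

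3. Substitute $\zeta=1/t^2$. The part of $B_V$ that comes from $l=1$, the first term of $F$, and $|t|>1/8$ is
\[\gamma(x)\int_0^{64}e^{-\ip{v,x}^2/2\zeta}\,d\zeta.\]
By~\eqref{eq:g}, adding $\tilde g\gamma$ adds a positive atom at $\zeta_0$ and changes the density $1$ of this integral by at most $4n^2\beta\le1/2$.
\end{proof}

\subsection{Passing to a Uniform Mixture}\label{sec:design}

\begin{lemma}[Equal weights]\label{lem:design}
Let $G$ be the normalization of either $\gamma+B_V$ or $\gamma+B_V+\tilde g(\ip{v_1,x})\gamma$. If $C$ is large enough, then for every $k\ge K^C$ there is a uniform mixture of $k$ centered Gaussians within distance $2^{-K-1}$ of $G*N(0,\zeta_0I)$. Its covariances lie between $\zeta_0I$ and $2dI$.
\end{lemma}
\begin{proof}
\emph{The parameter space.} For each $l\in[d]$ and $0\le j\le d$, take a copy of the rectangle $[0,1]\times[-\pi/2,\pi/2]$. Assign to its point $(r,\varphi)$ the covariance $r^2\Sigma_j(\varphi)$ if $j\ge1$, and $\Sigma_0(\varphi)$ if $j=0$, both defined with $v=v_l$. The point $(1,0)$ of every rectangle is assigned $I$. Gluing these points together gives a path-connected space $X$ and a continuous map $\Sigma$ from $X$ to matrices between $0$ and $(d+2)I$.

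By Lemmas~\ref{lem:components} and~\ref{lem:plant}, $G=\int_X\gamma_\Sigma\,d\nu$ for a probability measure $\nu$. (For $j=0$, spread the mass uniformly over $r$.) We have $|t_j|\ge|\sin\varphi|/2$, so $|t_j|^3\mu(t_j)\ge\sin^4\varphi/16$. Also $\ip{v_l,\xi_j}$ is a sinusoid in $\varphi$ of amplitude at least $1$. Hence on each rectangle $\nu$ has density at least
\begin{equation}\label{eq:density}
K^{-O(1)}\,|\sin\varphi|\,\sin^2(\varphi-\varphi_0),
\end{equation}
where $\varphi_0$ depends on the rectangle.

\emph{Polynomial approximation.} Let $\mathcal P$ be the space of continuous functions on $X$ that are, on each rectangle, polynomials of degree less than $D$ in each of $r$ and $\varphi$. For $f:\R^d\to[-1,1]$, let $u_f=\int f\gamma_{\Sigma+\zeta_0I}$, a function on $X$. We claim that for some $D=K^{O(1)}$, every $u_f$ is uniformly within $2^{-K-2}$ of $\mathcal P$.

Move $r$ and $\varphi$ by complex amounts of size at most $\rho=c_0\zeta_0/d^2$, for a small constant $c_0$. The matrix $S=\Sigma+\zeta_0I$ changes by $O(d\rho)$ in norm, so it becomes $S^{1/2}(I+E)S^{1/2}$ with $\norm E\le1/(4d)$. The corresponding complex Gaussian density has $L^1$ norm
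\[|\det(I+E)|^{-1/2}\det\bigl(\mathrm{Re}\,(I+E)^{-1}\bigr)^{-1/2}=O(1).\]
Thus $u_f$ is analytic and bounded by $O(1)$ on the $\rho$-neighborhood of each rectangle. By Bernstein's estimate, its Chebyshev coefficient of index $(i,i')$ is $O((1+\rho/2)^{-i-i'})$. Truncation to degree less than $D$ has error $O(\rho^{-2}(1+\rho/2)^{-D})$. Add a constant on each rectangle so that the truncation agrees with $u_f$ at the gluing point. This at most doubles the error, and the claim follows.

\emph{The design.} Let $P\in\mathcal P$, and consider a rectangle on which $\sup|P|$ is attained. Lemma~\ref{lem:kernel}, applied in each variable, shows that $\sup|P|$ is at most $16D^4$ times the average of $|P|$ on that rectangle. The bound~\eqref{eq:density} is at least $K^{-O(1)}$ outside a subset of relative area $1/(32D^4)$. That subset accounts for at most $\frac12\sup|P|$ in the previous inequality. Therefore $\sup|P|\le K^{O(1)}\int|P|\,d\nu$. If $P$ has mean zero, then $\int|P|\,d\nu\le2|\inf P|$.

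So Fact~\ref{fact:kane} applies to the mean-zero functions in $\mathcal P$, with $\Gamma\le K^{O(1)}$ and $M\le d(d+1)D^2$. It gives points $x_1,\dots,x_k\in X$ whose average agrees with $\nu$ on $\mathcal P$. By the claim, $\frac1k\sum_iN(0,\Sigma(x_i)+\zeta_0I)$ and $G*N(0,\zeta_0I)$ agree on every $f$ up to $2^{-K-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:embed}}

Let $\cM_0$ be the mixture that Lemma~\ref{lem:design} gives for $\gamma+B$. Given $v$, choose an orthonormal basis $V$ with $v_1=v$, and let $\cM_v$ be the mixture it gives for $\gamma+B_V+\tilde g\gamma$. The condition numbers are at most $2d/\zeta_0=K^{O(1)}$. By~\eqref{eq:same} and Lemma~\ref{lem:plant}, the function $\gamma+B_V+\tilde g\gamma$ is within $O(e^{-K^2/2})$ of $A_v+B$ in $L^1$. This proves property~1.

For property~2, consider the test function $\cos(\ip{v,x}/\sqrt{\zeta_0})$. Convolution with $N(0,\zeta_0I)$ multiplies its expectation by $e^{-1/2}$. By Lemma~\ref{lem:plant} and property~1, its expectations under $\cM_v$ and $\cM_0$ differ by at least $p\beta\sqrt{\zeta_0}/6-O(2^{-K})\ge K^{-O(1)}$.

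Finally, $c$ is explicit. The mixing densities $m_j$ of $B$ are explicit and bounded by $K^{O(1)}$, because $m_j\le d^{3/2}(1+2|t_j|)\mu(t_j)$. So we can sample from $p(A+B)$ by rejection sampling on the parameters, using one sample of $A$. \qed

\section{Hardness of Learning Mixtures of Centered Gaussians}

Let $C$ be the constant of Theorem~\ref{thm:embed}. Let $\mathcal U_{d,k}$ be the class of uniform mixtures of $k$ centered Gaussians on $\R^d$ with condition number at most $k$.

\begin{theorem}[SQ lower bound]\label{thm:sq}
Let $d$ be large and $k\ge d^C$. Every SQ algorithm that learns $\mathcal U_{d,k}$ to error $1/k$ makes more than $2^{d/60}$ queries or a query of tolerance less than $2^{-d/60}$.
\end{theorem}

\begin{theorem}[Reduction from LWE]\label{thm:lwe}
Let $d$ be large, $d\le q\le\poly(d)$ and $\alpha\le1$. Suppose the secret satisfies $0<\norm s\le q/\sqrt d$ with probability $1-o(1)$. Let $k\ge(7q)^C$. If $\mathcal U_{d,k}$ can be learned to error $1/k$ in time $T\le2^{d/2}$, then LWE can be solved with advantage $0.9$ in time $T\cdot\poly(d)$.
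\end{theorem}

\subsection{Proof of Theorem~\ref{thm:sq}}

Apply Theorem~\ref{thm:embed} with $K=d$, and let $v,v'$ be independent uniform unit vectors. We use a pairwise correlation argument, as in~\cite{DKS17}. Inner products of functions are in $L^2(\gamma)$.

Fix $\omega\ge d$ and put $\psi_v(x)=\cos(\omega\ip{v,x})$. Then
\[\ip{\psi_v,\psi_{v'}}=\tfrac12\bigl(e^{-\omega^2(1-\ip{v,v'})}+e^{-\omega^2(1+\ip{v,v'})}\bigr),\]
and $|\ip{v,v'}|\ge1/2$ has probability at most $2e^{-d/8}$. Let $|f|\le1$, and let $\sigma_v$ be the sign of $\ip{f,\psi_v}$. By Cauchy--Schwarz,
\[\E_v|\ip{f,\psi_v}|=\ip{f,\E_v\sigma_v\psi_v}\le\Bigl(\E_{v,v'}|\ip{\psi_v,\psi_{v'}}|\Bigr)^{1/2}\le\bigl(e^{-d^2/2}+2e^{-d/8}\bigr)^{1/2}.\]
Apply this to $f*N(0,\zeta_0I)$ and average over $\omega$, recalling that $c$ vanishes below $d$. With property~1 of Theorem~\ref{thm:embed}, we obtain for every query $f$
\[\E_v\Bigl|\E_{\cM_v}f-\E_{\cM_0}f\Bigr|\le2^{-d/20}.\]

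Suppose a learner makes at most $2^{d/60}$ queries, each of tolerance at least $2^{-d/60}$. Answer every query with $\E_{\cM_0}f$. The output is then $1/k$-close to $\cM_0$ with probability $2/3$. The queries do not depend on $v$. By Markov's inequality and a union bound, all the answers are also valid for $\cM_v$, except with probability $2^{-d/60}$. So the output is $1/k$-close to $\cM_v$ with probability $2/3-o(1)$. With positive probability it is close to both, which contradicts $\dtv(\cM_0,\cM_v)\ge10/k$. \qed

\subsection{Proof of Theorem~\ref{thm:lwe}}

Apply Theorem~\ref{thm:embed} with $K=7q$. Steps 2 and 3 in the proof of the next lemma are from~\cite{GVV22}. Rescaling LWE samples by varying amounts also appears in~\cite{DKMR22}.

\begin{lemma}[Sampling $A_v$]\label{lem:sampler}
There is an efficient procedure that takes a number $L\in[1,q/\sqrt d]$ and an expected $O(1)$ samples $(\mathbf a,b)$, and outputs a point of $\R^d$. Up to total variation distance $O(2^{-d})$, the output has law $\gamma$ if $b$ is uniform, and law $A_{s/\norm s}$ if the samples are LWE samples with $\norm s=L$.
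\end{lemma}
\begin{proof}
Let $\tau=\sqrt d/q$ and $\eta=\exp(-2\pi^2(\alpha^2+\tau^2L^2))$. Then $\eta\ge e^{-4\pi^2}\ge\sup|c|$ for large $d$. The procedure is as follows.
\begin{enumerate}
\item Draw $\omega$, and put $\rho=\max(\omega,K)/(2\pi L)\ge\sqrt d$.
\item Take a sample $(\mathbf a,b)$, and put $u=\mathbf a/q+N(0,\tau^2I)\bmod\Z^d$.
\item Draw $x'\in u+\Z^d$ with probability proportional to $\gamma_{\rho^2I}(x')$.
\item With probability $\frac12(1+c(\omega)\cos(2\pi b)/\eta)$, output $x=x'/\rho$. Otherwise start again.
\end{enumerate}
Suppose the samples are LWE samples with $\norm s=L$. For $m\in\Z^d$,
\[\E\,e^{2\pi ib}e^{-2\pi i\ip{m,u}}=e^{-2\pi^2(\alpha^2+\tau^2\norm m^2)}\cdot\mathbf 1[m\in s+q\Z^d].\]
For $z\in\Z^d\setminus\{0\}$ we have $\norm{s+qz}\ge q\norm z/2$, and $\sum_{z\ne0}e^{-\pi^2d\norm z^2/2}\le2^{-d}$. So the law of $u$, weighted by $\cos(2\pi b)$, has density $\eta\cos(2\pi\ip{s,u})\pm2^{-d}$ on the torus. In the same way, the unweighted law of $u$ has density $1\pm2^{-d}$. By Poisson summation, the normalizing sum $\sum_z\gamma_{\rho^2I}(u+z)$ in step~3 is also $1\pm2^{-d}$.

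Let $v=s/L$. Since $s$ is an integer vector, $\cos(2\pi\ip{s,u})=\cos(2\pi\ip{s,x'})$. This equals $\cos(\omega\ip{v,x})$ whenever $c(\omega)\ne0$. Hence, given $\omega$, one round outputs $x$ with sub-probability density
\[\tfrac12\gamma(x)\bigl(1+c(\omega)\cos(\omega\ip{v,x})+O(2^{-d})\bigr).\]
Averaging over $\omega$ and normalizing gives $A_v$. If $b$ is uniform, the cosine term has mean zero and we get $\gamma$.
\end{proof}

We now describe the distinguisher. Let $\delta=K^{-C}\ge1/k$. For each integer value of $L^2$ in $[1,q^2/d]$, let $\mathcal D$ be the result of applying $\Phi$ to the output of Lemma~\ref{lem:sampler}. Repeat the following test a large constant number of times.
\begin{enumerate}
\item Run the learner on $\mathcal D$ and on $\Phi(\gamma)$, obtaining densities $H$ and $H_0$. Cut off every run and every evaluation after $T$ steps.
\item Let $S=\{x:H(x)>H_0(x)\}$. Estimate $\mathcal D(S)-\Phi(\gamma)(S)$ to within $\delta$, from $O(\delta^{-2}\log q)$ fresh samples.
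\end{enumerate}
Answer ``LWE'' if some estimate exceeds $3\delta$. The total time is $T\cdot\poly(d)$.

If $b$ is uniform, then $\mathcal D$ is $O(2^{-d})$-close to $\Phi(\gamma)$ for every $L$. So with probability $0.99$ no estimate exceeds $3\delta$.

In the LWE case, take $L=\norm s$. The two distributions are $O(2^{-d})$-close to $\cM_v$ and $\cM_0$, and the learner reads at most $2^{d/2}$ samples. So both runs succeed with probability at least $4/9-o(1)$. When they do,
\[\cM_v(S)-\cM_0(S)\ge H(S)-H_0(S)-2\delta=\dtv(H,H_0)-2\delta\ge6\delta.\]
Thus with probability $0.99-o(1)$ some estimate exceeds $3\delta$. \qed

\section{Learning Mixtures of Centered Gaussians}

In this section we assume $\eps\le\wmin/2$, which costs nothing. Then $k\le1/\wmin\le1/(2\eps)$, and all bounds can be written in terms of $\eps$.

\begin{theorem}[Main theorem, algorithm]\label{thm:alg}
There is a constant $C$ such that the following holds. Let $\cM=\sum_{i\le k}w_iN(0,\Sigma_i)$ with $w_i\ge\wmin$ and $I\preceq\Sigma_i\preceq\kappa I$. Let $\eps\le\wmin/2$ and $\dtv(\cM',\cM)\le\eps^C$. There is an algorithm that takes $k,\wmin,\kappa,\eps$ and $\poly(d,\log\kappa,1/\eps)$ samples of $\cM'$, and runs in time $\poly(d,\log\kappa)\cdot2^{\poly(1/\eps)}$. With probability $0.99$ it outputs a mixture $\widehat\cM$ of $k$ centered Gaussians with $\dtv(\widehat\cM,\cM)\le\eps$.
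\end{theorem}

\begin{corollary}[Clustering]\label{cor:cluster}
Suppose in addition that distinct components are at total variation distance at least $1-\eps^C$. Assign each point to its most likely component under $\widehat\cM$. Up to a permutation of the labels, a sample from any component of $\cM$ is misclassified with probability at most $2\eps/\wmin$.
\end{corollary}

\textbf{Proof outline.} Section~\ref{sec:warm} shows that a good hypothesis gives a rough estimate of every covariance. Section~\ref{sec:isolate} uses rough estimates to discard the components far from a chosen one. Section~\ref{sec:subspace} finds a small space that nearly contains the chosen covariance. Section~\ref{sec:algproof} iterates over noise levels.

\subsection{Warm Starts}\label{sec:warm}

\begin{definition}[Closeness]
We say that $\Sigma$ is \emph{$\Delta$-close} to $H\succ0$ if $H/\Delta\preceq\Sigma\preceq\Delta H$ and $\norm{H^{-1/2}\Sigma H^{-1/2}-I}_F\le\Delta$.
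\end{definition}

Let $\lambda_1,\dots,\lambda_d$ be the eigenvalues of $H^{-1/2}\Sigma H^{-1/2}$. The Bhattacharyya coefficient is
\[\BC(\Sigma,H)=\int\sqrt{\gamma_\Sigma\gamma_H}=\prod_{l}\Bigl(\frac{1+\lambda_l}{2\sqrt{\lambda_l}}\Bigr)^{-1/2}.\]
If $o=\int\min(\gamma_\Sigma,\gamma_H)$, then $o\le\BC(\Sigma,H)\le\sqrt{2o}$.

\begin{lemma}[Hypotheses give warm starts]\label{lem:warm}
Let $\widehat\cM=\sum_{j\le k}\hat w_jN(0,H_j)$ satisfy $\dtv(\widehat\cM,\cM)\le\eps$. For every $i$ there is $j$ with $\BC(\Sigma_i,H_j)\ge\eps^2$, and $\Sigma_i$ is $\eps^{-O(1)}$-close to this $H_j$.
\end{lemma}
\begin{proof}
We have $\sum_j\int\min(\gamma_{\Sigma_i},\gamma_{H_j})\ge\int\min(w_i\gamma_{\Sigma_i},\widehat\cM)\ge w_i-\eps\ge\eps$. So some term is at least $\eps/k\ge\eps^2$. For this $j$,
\[1+\sum_l\frac{(\sqrt{\lambda_l}-1)^2}{2\sqrt{\lambda_l}}\le\prod_l\frac{1+\lambda_l}{2\sqrt{\lambda_l}}\le\eps^{-4}.\]
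This bounds each $\lambda_l$ and $1/\lambda_l$ by $4\eps^{-8}$, and then it bounds $\sum_l(\lambda_l-1)^2$ by $\eps^{-O(1)}$.
\end{proof}

\subsection{Discarding Far Components}\label{sec:isolate}

\begin{lemma}[Isolation]\label{lem:isolate}
Suppose we are given $H_1=I,H_2,\dots,H_k$ such that each $\Sigma_i$ is $\Delta$-close to one of them, and $\Sigma_1$ is $\Delta$-close to $H_1$. Let $\ell\ge\log_2(10k)$ be an integer. In polynomial time we can compute a matrix $0\preceq Q\preceq I$ and a rejection rule that accepts a sample of $\cM$ with probability at least $\wmin/2$. The accepted samples are $O(k2^{-\ell}/\wmin)$-close in total variation to a mixture $\sum_{i\in S}p_iN(0,\Sigma_i')$, where
\[\Sigma_i'=(\Sigma_i^{-1}+Q)^{-1},\qquad 1\in S,\qquad p_1\ge\wmin/2,\qquad\norm{\Sigma_i'-I}_F\le(2k\ell\Delta)^{O(1)}\ \text{ for }i\in S.\]
\end{lemma}
\begin{proof}
Fix for each component an $H_j$ to which it is close, and call it the reference of that component.

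\emph{Bounding spectral norms.} Let $P_j$ be the projection onto the top $\min(\ell,d)$ eigenvectors of $H_j$. Put $\theta=1/(k\ell\Delta)$ and $Q=\theta\sum_jP_j$, so that $\operatorname{tr}Q\le1/\Delta$. Keep a sample $x$ with probability $e^{-x^\top Qx/2}$. This replaces $\Sigma_i$ by $\Sigma_i'$ and multiplies $w_i$ by $\det(I+\Sigma_iQ)^{-1/2}$. For $i=1$ the factor is at least $e^{-\operatorname{tr}(\Sigma_1Q)/2}\ge0.6$.

Call $H_j$ \emph{wide} if it has at least $\ell$ eigenvalues of size at least $3\Delta/\theta$. If $\Sigma_i$ has a wide reference $H_j$, then $\Sigma_i\succeq(3/\theta)P_j$. Its weight is then multiplied by at most $2^{-\ell}$, and we count it as error.

If the reference $H_j$ is not wide, then $H_j^{-1}\succeq\frac\theta{3\Delta}(I-P_j)$. So both $\Sigma_i'$ and $H_j'=(H_j^{-1}+Q)^{-1}$ have norm at most $\lambda=3\Delta^2/\theta$. Dropping indices,
\[\Sigma'-H'=(\Sigma'\Sigma^{-1/2})(\Sigma^{-1/2}H^{1/2})(H^{-1/2}\Sigma H^{-1/2}-I)(H^{-1/2}H').\]
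Since $\Sigma'\Sigma^{-1}\Sigma'\preceq\Sigma'$, and likewise for $H$, the outer factors have norm at most $\sqrt\lambda$. Hence $\norm{\Sigma_i'-H_j'}_F\le\Delta^2\lambda$. Also $\norm{H_1'-I}_F\le\operatorname{tr}Q\le1$.

\emph{Bounding Frobenius norms.} Let $\Gamma$ be a large constant times $\ell\Delta^2\lambda$. For each non-wide $H_j$ with $\norm{H_j'-I}_F>(2k+4)\Gamma$, apply the following test. Let $E_j=(H_j'-I)/\norm{H_j'-I}_F$. By the pigeonhole principle, one of the $k+1$ thresholds $2\Gamma,4\Gamma,\dots,(2k+2)\Gamma$ is at distance at least $\Gamma$ from all $k$ numbers $\ip{E_j,H_{j'}'-I}$. Reject $x$ if $\ip{E_j,xx^\top-I}$ exceeds this threshold.

Consider a component with a non-wide reference $H_{j'}$. By the Hanson--Wright inequality, the statistic differs from $\ip{E_j,H_{j'}'-I}$ by less than $\Gamma$, except with probability $2^{-\ell}$. So each test keeps or removes the whole component, up to a $2^{-\ell}$ fraction. Component~$1$ passes every test, and a component with reference $H_j$ fails test $j$. Let $S$ be the set of components with non-wide references that pass all tests. They satisfy $\norm{\Sigma_i'-I}_F\le(2k+5)\Gamma$. The total error before normalization is at most $k2^{-\ell}$.
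\end{proof}

\subsection{Finding a Small Space of Matrices}\label{sec:subspace}

Consider a mixture $\sum_{i\le k}p_iN(0,I+A_i)$ with $p_1\ge\wmin/2$ and $\norm{A_i}_F\le R$, where $R\ge1$. Let $\mathrm{He}_m$ be the $m$-th Hermite tensor. For $x=\Sigma^{1/2}z$ with $z\sim N(0,I)$ and $\Sigma=I+A$, the generating function of the Hermite tensors gives
\[\mathrm{He}_4(x)=\operatorname{Sym}\bigl(3A\otimes A+6A\otimes(\Sigma^{1/2})^{\otimes2}\mathrm{He}_2(z)+(\Sigma^{1/2})^{\otimes4}\mathrm{He}_4(z)\bigr).\]
Under the mixture, $\mathrm{He}_4(x)$ therefore has covariance of norm $O(R^4)$ and mean
\[T=3\sum_ip_i\operatorname{Sym}(A_i\otimes A_i).\]
The next proof treats a low-rank part of $A_1$ and a part of small spectral norm separately, as in~\cite{BDJ22}.

\begin{lemma}[Subspace finding]\label{lem:subspace}
Given a symmetric tensor $\widehat T$ with $\norm{\widehat T-T}_F\le\tau\le1$, we can compute in time $\poly(d)$ a space of symmetric matrices of dimension at most $k+(4R^2/\tau)^4$. Its Frobenius distance from $A_1$ is $O(k^{1/4}R^{3/4}\wmin^{-1/2}\tau^{1/8})$.
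\end{lemma}
\begin{proof}
View $\widehat T$ as a $d\times d^3$ matrix. Let $U$ be the span of its left singular vectors with singular value greater than $\tau$. Since $\norm{\widehat T}_F\le4R^2$, we have $\dim U\le(4R^2/\tau)^2$. A unit vector $v\perp U$ has $\norm{T(v,\cdot,\cdot,\cdot)}_F\le2\tau$. So for every unit vector $u$,
\begin{align*}
T(v,v,v,v)&=3\sum_ip_i(v^\top A_iv)^2\le2\tau,\\
T(v,v,u,u)&=\sum_ip_i\bigl[(v^\top A_iv)(u^\top A_iu)+2(u^\top A_iv)^2\bigr]\le2\tau.
\end{align*}
By the first line and Cauchy--Schwarz, $\bigl|\sum_ip_i(v^\top A_iv)(u^\top A_iu)\bigr|\le R\sqrt\tau$. Let $\Pi$ be the projection onto $U^\perp$. The second line now gives $p_i\norm{A_i\Pi}^2\le2R\sqrt\tau$ for all $i$. Hence
\begin{equation}\label{eq:small}
\sum_ip_i\norm{A_i\Pi}\le\sqrt{2kR}\,\tau^{1/4}.
\end{equation}

Next view $T$ as an operator on symmetric matrices,
\[T(Y)=\sum_ip_i\bigl(\ip{A_i,Y}A_i+2A_iYA_i\bigr).\]
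Let $\mathcal V$ be the space of symmetric matrices with range in $U$. Every $Y\in\mathcal V^\perp$ satisfies $Y=\Pi Y+(I-\Pi)Y\Pi$, so $\norm{A_iYA_i}_F\le2R\norm{A_i\Pi}\norm Y_F$. By~\eqref{eq:small}, for $Y\in\mathcal V^\perp$ with $\norm Y_F=1$,
\[\Bigl|\ip{Y,\widehat T(Y)}-\sum_ip_i\ip{A_i,Y}^2\Bigr|\le\tau',\qquad\text{where }\tau'=O(\sqrt k\,R^{3/2}\tau^{1/4}).\]
Let $\mathcal W$ be the span of the top $k$ eigenvectors of the compression of $\widehat T$ to $\mathcal V^\perp$. The form $\sum_ip_i\ip{A_i,Y}^2$ has rank at most $k$, so by Weyl's inequality the remaining eigenvalues are at most $\tau'$. Thus every unit $Y$ orthogonal to $\mathcal V+\mathcal W$ has $p_1\ip{A_1,Y}^2\le2\tau'$. We output $\mathcal V+\mathcal W$.
\end{proof}

\begin{lemma}[Refinement]\label{lem:refine}
Suppose each $\Sigma_i$ is $\Delta$-close to one of the given matrices $H_1,\dots,H_k$, where $\Delta=\eps^{-O(1)}$. Let $C$ be large enough, and let $0<\delta<1/2$. With probability $1-\delta$ we can find a mixture of $k$ centered Gaussians within distance $\eps$ of $\cM$. This takes $\poly(d,1/\eps,\log(1/\delta))$ samples of $\cM'$ and time $\poly(d,\log(1/\delta))\cdot2^{\poly(1/\eps)}$.
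\end{lemma}
\begin{proof}
Carry out the following steps for each $H_j$, in coordinates where $H_j=I$. We analyze them for a component close to $H_j$, say $\Sigma_1$.

Apply Lemma~\ref{lem:isolate} with $\ell=\lceil C\log_2(1/\eps)\rceil$, and let $R=(2k\ell\Delta)^{O(1)}$ be the resulting Frobenius bound. The accepted samples of $\cM'$ are $O(\eps^{C-2})$-close to the mixture in that lemma. By Fact~\ref{fact:mean}, we can estimate its tensor $T$ to error $\tau=\Theta(R^2\eps^{C/2-1})$ with probability $0.8$.

Let $\eta=c_0\eps\Delta^{-3}$ for a small constant $c_0$. Since $R$ grows only polynomially with $C$, the distance in Lemma~\ref{lem:subspace} is at most $\eta$ when $C$ is large. The space given by that lemma has dimension $\poly(1/\eps)$. Take an $\eta$-net of its ball of radius $R$. The net has $2^{\poly(1/\eps)}$ points, and one of them, $\widehat A$, satisfies $\norm{I+\widehat A-\Sigma_1'}_F\le2\eta$.

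For each point $\widehat A$ of the net, record $\widehat\Sigma=((I+\widehat A)^{-1}-Q)^{-1}$ if it is defined and positive definite. Since $\Sigma_1'\succeq I/(2\Delta)$, the good point gives $\norm{\widehat\Sigma^{-1}-\Sigma_1^{-1}}_F=O(\Delta^2\eta)$. Since $\Sigma_1\preceq\Delta I$, we get
\[\dtv(\gamma_{\widehat\Sigma},\gamma_{\Sigma_1})=O\bigl(\norm{\Sigma_1^{1/2}\widehat\Sigma^{-1}\Sigma_1^{1/2}-I}_F\bigr)=O(c_0\eps).\]

After $O(\log 2k)$ repetitions, the recorded matrices include such an estimate of every component, with probability at least $1/2$. Form all mixtures of $k$ recorded Gaussians with weights from a grid of mesh at most $c_0\eps/k$. There are $2^{\poly(1/\eps)}$ of them, and one is $O(c_0\eps)$-close to $\cM$. Repeat the whole process $O(\log(1/\delta))$ times and apply Fact~\ref{fact:tournament} to the union of the lists.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg} and Corollary~\ref{cor:cluster}}\label{sec:algproof}

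\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $\cM_\sigma=\cM*N(0,\sigma I)$. Adding noise to the samples gives access to a distribution within $\eps^C$ of $\cM_\sigma$. Lemmas~\ref{lem:warm}--\ref{lem:refine} do not use the bound $\kappa$, so they apply to $\cM_\sigma$. The algorithm is as follows.
\begin{enumerate}
\item Set $\sigma=\kappa\sqrt d$ and $H_1=\dots=H_k=\sigma I$.
\item Apply Lemma~\ref{lem:refine} to $\cM_\sigma$. Replace $H_1,\dots,H_k$ by the covariances of the output.
\item If $\sigma=0$, return the output. Otherwise, set $\sigma$ to $0$ if $\sigma\le1/(2\sqrt d)$, and to $(1-1/(2\sqrt d))\sigma$ if not. Go to step~2.
\end{enumerate}
There are $O(\sqrt d\log(2\kappa d))$ rounds, and we choose $\delta$ so that all of them succeed with probability $0.99$.

It remains to check the hypothesis of Lemma~\ref{lem:refine}. In the first round, every $\Sigma_i+\sigma I$ is $2$-close to $\sigma I$. After a successful round, Lemma~\ref{lem:warm} shows that each $\Sigma_i+\sigma I$ is $\Delta_0$-close to some $H_j$, for a fixed $\Delta_0=\eps^{-O(1)}$. Step~3 subtracts from it a matrix $D$ with $0\preceq D\preceq(\Sigma_i+\sigma I)/(2\sqrt d)$. Then $\norm{H_j^{-1/2}DH_j^{-1/2}}_F\le\Delta_0/2$, and the new covariance is at least half of the old one. So it is $2\Delta_0$-close to $H_j$.
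\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cluster}]
We first show that for positive definite $S_1,S_2,S_3$,
\begin{equation}\label{eq:triangle}
\BC(S_1,S_3)\ge\bigl(\BC(S_1,S_2)\,\BC(S_2,S_3)\bigr)^2.
\end{equation}
We have $-\log\BC(S,S')=\sum_l\psi(\log s_l)$, where $s_l$ are the singular values of $S^{-1/2}S'^{1/2}$ and $\psi=\frac12\log\cosh$. By Horn's inequality, the logarithms of the singular values of a product are majorized by the sum of the corresponding sorted vectors for the factors. The function $\psi$ is convex and satisfies $\psi(2x)\le4\psi(x)$, so $\psi(x+y)\le2\psi(x)+2\psi(y)$. This gives~\eqref{eq:triangle}.

Let $H_1,\dots,H_k$ be the covariances of $\widehat\cM$. By Lemma~\ref{lem:warm}, each $i$ has an index $j(i)$ with $\BC(\Sigma_i,H_{j(i)})\ge\eps^2$. For $i'\ne i$, the separation and~\eqref{eq:triangle} give
\[\BC(\Sigma_i,H_{j(i')})\le(2\eps^C)^{1/4}\eps^{-2}\le\eps^3.\]
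In particular $i\mapsto j(i)$ is a bijection. On the region assigned to $j$ we have $\widehat\cM\le k\gamma_{H_j}$, and so
\[w_i\gamma_{\Sigma_i}\le(\cM-\widehat\cM)_++k\min(\gamma_{\Sigma_i},\gamma_{H_j}).\]
Integrating over the regions with $j\ne j(i)$ shows that the misclassified mass of $w_i\gamma_{\Sigma_i}$ is at most $\eps+k^2\eps^3\le2\eps$.
\end{proof}

\end{document}
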